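\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\e}{\epsilon}
\newcommand{\mc}{\mathcal}

\title{Arnold diffusion in Froeschl\'e maps\\ and the drift of adiabatic invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Arnold diffusion for an explicit nearly integrable symplectic map and all sufficiently small values of its only small parameter. The map consists of three standard maps coupled through a positive definite kinetic energy. When the perturbation has size $\e^2$, an action changes by an amount independent of $\e$ in at most $e^{C/\e}$ iterates. We also study the four-dimensional near identity map of Gelfreich, Sim\'o and Vieiro, which models a double resonance. We show that its adiabatic invariant drifts across any bounded interval of large values, and we find the exact exponential rate of the drift along a family of homoclinic loops. Both results follow from asymptotic formulae for the jumps of adiabatic invariants near a complex singularity of the limit flow. The proofs use neither genericity nor computer assistance.
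\end{abstract}

\section{Introduction}

A symplectic map close to the identity is accurately approximated by the flow of an autonomous Hamiltonian, which is therefore an adiabatic invariant of the map. In the analytic case this invariant is preserved for an exponentially long time \cite{Nei84,BG94}, and interpolating vector fields allow one to compute it from iterates of the map \cite{GV18,GV24}. These results bound the speed of the drift from above. They do not tell us whether the invariant of a given map drifts at all.

This question is a part of the problem of Arnold diffusion. In Arnold's example \cite{Arn64}, as in the later analytic examples \cite{Bes96,Zha11}, the perturbation has two parts, one exponentially smaller than the other. For systems with a single small parameter, diffusion has been established for generic smooth perturbations \cite{BKZ16,KZ20,CX15}. In the analytic class there is a genericity theorem for a priori chaotic maps \cite{GT17}, and the recent preprint \cite{Gul26} treats a residual set of nearly integrable Hamiltonians, without an estimate of the time. Such theorems do not decide the question for any particular system. For particular maps, drift has been proved with computer assistance when the unperturbed map is already strongly chaotic \cite{CGMM}. For the nearly integrable maps of the type introduced by Froeschl\'e \cite{Fro71}, all the evidence known to us is numerical (see e.g. \cite{GLF05}).

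In this paper we prove diffusion for two maps of this type. Let
\begin{equation}\label{h}
h(\psi,J)=\tfrac12\langle AJ,J\rangle+V(\psi),\qquad
A=\begin{pmatrix}a_1&a_2\\a_2&a_3\end{pmatrix},\qquad V=-\cos\psi_1-\eta\cos\psi_2,
\end{equation}
and define a symplectic map of $\mathbb T^2\times\mathbb R^2$ by
\begin{equation}\label{T}
T_\e:(\psi,J)\mapsto(\bar\psi,\bar J),\qquad \bar J=J-\e\,\partial_\psi h(\psi),\quad \bar\psi=\psi+\e\,\partial_Jh(\bar J).
\end{equation}
This is the model of a double resonance from \cite{GSV13}. Gelfreich and Vieiro \cite{GV18} studied it for
\begin{equation}\label{par}
a_1=1,\qquad a_2=1/2,\qquad a_3=5/4,\qquad \eta=1/2 .
\end{equation}
They expected its adiabatic invariant to change by order one in an exponentially long time, although no drift was visible in $10^{10}$ iterates. We assume throughout that
\begin{equation}\label{H1}
A\text{ is positive definite},\qquad \eta>0,\qquad 0<a_2<a_1,\qquad 2a_2/a_3\notin\mathbb Z .
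\end{equation}
The values \eqref{par} satisfy these conditions. We write $\kappa=a_2/a_3$, $\beta=a_2/a_1$ and $b=a_1-a_2^2/a_3$.

The second map, $\widehat T_\e$, acts on $\mathbb T^3\times\mathbb R^3$. It is defined by \eqref{T} with $h$ replaced by
\begin{equation}\label{hh}
\hat h=h(\psi,J-J_3\mathbf c)+\tfrac12J_3^2-\mu\cos\psi_3,\qquad \mathbf c=(c_1,c_2).
\end{equation}
Up to scaling, this is the general system of three standard maps coupled through the kinetic energy. In terms of the actions $(\e J,\e J_3)$, it is a perturbation of size $\e^2$ of a fixed integrable map with a positive definite twist. We assume that
\begin{equation}\label{H2}
\mu\ne0,\qquad 0<\nu:=c_1+\beta c_2<\tfrac14,\qquad
\inf_{j\in\mathbb Z,\,k\ge1}k^{2.05}\Bigl|\langle\mathbf c,m\rangle-\frac jk\Bigr|>0
\end{equation}
for every $m\in\mathbb Z^2\setminus\{0\}$. The last condition holds for almost every $\mathbf c$. By Roth's theorem it also holds if $c_1,c_2$ are algebraic and $1,c_1,c_2$ are rationally independent. For example, one can take \eqref{par}, $\mu=1$ and $\mathbf c=(\sqrt2/10,\sqrt3/10)$.

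\begin{theorem}\label{Thm6}
Assume \eqref{H1} and \eqref{H2}. There are constants $\omega_-<\omega_+$ and $C,\e_0>0$ such that, for every $\e\in(0,\e_0)$, the map $\widehat T_\e$ has a trajectory which passes from $\{\e J_3<\omega_-\}$ to $\{\e J_3>\omega_+\}$ in at most $e^{C/\e}$ iterates.
\end{theorem}

To state the result for $T_\e$ we need some facts about the flow of $h$, called the limit flow. We will show that every level $h=E$ with $E>E_0$ contains a hyperbolic periodic orbit $\gamma_E$ and a transversal homoclinic orbit $\Gamma_E$. The latter is analytic in a strip of half-width
\begin{equation}\label{rho}
\rho(E)=\frac{\log E+O(1)}{\sqrt{2bE}}
\end{equation}
and in no wider strip. The adiabatic invariants of \cite{GV18} differ from $h$ by a constant and $O(\e)$, so we state the theorem in terms of $h$.

\begin{theorem}\label{Thm4}
Assume \eqref{H1}. Let $E_0<E_-<E_+$ and $\delta>0$, and let $\mc U$ be a sufficiently small neighbourhood of the union of $\gamma_E\cup\Gamma_E$ over $E\in[E_-,E_+]$. For every sufficiently small $\e>0$ the map $T_\e$ has trajectories which pass inside $\mc U$ from $\{h\le E_-\}$ to $\{h\ge E_+\}$. The least number $n_\e$ of iterates in such a passage satisfies
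\[
\Bigl|\e\log n_\e-2\pi\max_{[E_-,E_+]}\rho\Bigr|<\delta .
\]
Moreover, for any passage of $n$ iterates, whether inside $\mc U$ or not,
\[
\e\log n\ge2\pi\frac{\log E_--C}{\sqrt{2E_-\max\{a_1,a_3\}}},
\]
where $C$ depends on $A$ and $\eta$ only.
\end{theorem}

For the values \eqref{par}, the ratio of the last exponent to the exponent in $\mc U$ tends to $4/5$ as $E_-\to\infty$. We do not compute $\e_0$, $\omega_+-\omega_-$ or $E_0$, so we make no claim about the low energy levels explored numerically in \cite{GV18}. Note also that in Theorem~\ref{Thm4} the actions $\e J$ change by an arbitrarily large multiple of the resonance width $\e$, whereas in Theorem~\ref{Thm6} an action changes by order one.

The main difficulty is that all changes of the invariants are exponentially small. In dimension six they are expected to be dominated by nearly resonant harmonics of high order, for which we have no lower bounds. We do not estimate these harmonics. Near a complex singularity of $\Gamma_E$ two computable harmonics dominate instead, and they show that the determinant which measures transversality is not too small there. Analyticity then gives a lower bound at some real point. To avoid the gaps created by resonances we use two families of periodic orbits, and travel along a line on which they are never resonant simultaneously. Switching between two periodic orbits was used for a different purpose in \cite{GT08}.

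Section~\ref{Se:flow} describes the limit flow and its singularities. In Section~\ref{Se:int} we compare the map with an interpolating flow near a singularity. Theorems~\ref{Thm4} and~\ref{Thm6} are proved in Sections~\ref{Se:4D} and~\ref{Se:6D}, which are independent of each other.

\section{The limit flow}\label{Se:flow}

From now on we denote the momenta by $p$, points by $x=(\psi,p)$ and the limit flow by $\Phi_h^t$. In this section we rescale time so that $a_3\eta=1$. The equations of motion and the energy are
\[
\ddot\psi=-A\nabla V(\psi),\qquad
h=\frac{\dot\psi_2^2}{2a_3}+\frac{(\dot\psi_1-\kappa\dot\psi_2)^2}{2b}+V(\psi).
\]
The map $\mc R(\psi,p)=(-\psi,p)$ is a reversor.

\subsection{Periodic and homoclinic orbits}

Let $d=(2bE)^{-1/2}$ and consider the part of the level $h=E$ where $\dot\psi_2$ is bounded and $\dot\psi_1>0$. In the coordinates $(\psi_2,\dot\psi_2)$ the return map to $\psi_1=0$ is analytic at $d=0$ and equals $\Id+2\pi d\,(\dot\psi_2,-\sin\psi_2)+O(d^2)$. So it has a hyperbolic fixed point near $(\pi,0)$, with local invariant manifolds of a size independent of $d$. Let $\gamma_E$ be the corresponding periodic orbit. Its period $T=2\pi d+O(d^2)$ and multiplier $\lambda=1+2\pi d+O(d^2)$ are analytic in $d$. Hence for large $E$
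\begin{equation}\label{lam}
T'(E)\ne0,\qquad\lambda'(E)\ne0,\qquad 1<\lambda^{100}<1.0005 .
\end{equation}

\begin{proposition}\label{Pro:hom}
For all large $E$ the orbit $\gamma_E$ has two $\mc R$-symmetric homoclinic orbits $\Gamma_E$ and $\Gamma'_E$, which are transversal in the energy level and pass through $\psi=0$ at $t=0$. Along them
\begin{equation}\label{vel}
\dot\psi_2=\pm2\cos(\psi_2/2)+O(\Omega^{-1}),\qquad \dot\psi_1=\Omega+\kappa\dot\psi_2+O(\Omega^{-1}),
\end{equation}
where the upper sign refers to $\Gamma_E$ and $\Omega=\sqrt{2bE}+O(E^{-1/2})$.
\end{proposition}

\begin{proof}
The substitution $\psi_2\mapsto-\psi_2$ changes the sign of $\kappa$. This sign plays no role in the proof, so we consider $\Gamma_E$ only. We use the Hamilton--Jacobi equation, as in \cite{LMS03,GOS10}.

Let $X(v)=4\arctan e^v-\pi$, so that $\dot X=2/\cosh v$. For a large $\Omega$ we put $\psi_2=X(v)$ and look for an invariant graph $p=\nabla S$ with
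\[
S=4\eta\sin(\psi_2/2)+b^{-1}\Omega(\psi_1-\kappa\psi_2)+W(v,\psi_1).
\]
With $E=\eta+\Omega^2/2b+E_1$, the equation $h=E$ becomes
\begin{equation}\label{HJ}
\mc LW+Q(W)=\cos\psi_1+E_1,
\end{equation}
where $\mc L=\partial_v+(\Omega+\kappa\dot X)\partial_{\psi_1}$ and $Q(W)=\frac{a_3}2(W_v/\dot X+\kappa W_{\psi_1})^2+\frac b2W_{\psi_1}^2$.

Fix $L$ so large that $|\kappa\dot X|\le\Omega/4$ and $|\ddot X/\dot X|\le\Omega/4$ in the wedge $\Re v+|\Im v|<\pi/2-L/\Omega$. Consider functions $g=\sum g_k(v)e^{ik\psi_1}$ whose coefficients are holomorphic in the wedge and $2\pi i$-periodic for $\Re v<-2$. They form a Banach algebra with the norm $\|g\|=\sum e^{|k|}\sup|g_k|$. A solution $W=\mc Gg$ of $\mc LW=g-g_0(-\infty)$ is given by $W_0'=g_0-g_0(-\infty)$ and
\[
W_k(v)=-\int_0^{\infty e^{\pm3\pi i/4}}g_k(v+s)\,e^{ik(\Omega s+\kappa X(v+s)-\kappa X(v))}\,ds,\qquad \pm k>0 .
\]
We get $|k\Omega W_k|\le C\sup|g_k|$, and the equation gives the same bound for $W_k'$. The functions $W_k'$ are holomorphic in $e^v$ and vanish at $e^v=0$. So the Schwarz lemma implies
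\[
\|W_v/\dot X\|+\Omega\|W_{\psi_1}\|\le C\|g\| .
\]
For $W^1=\mc G\cos\psi_1$ we differentiate under the integral and use $|\dot X(v+s)|\le|\dot X(v)|e^{\Omega|s|/4}$. This gives the better bound $\|W^1_v/\dot X\|\le C/\Omega$. Therefore $g\mapsto Q(W^1-\mc Gg)$ is a contraction of a ball of radius $C\Omega^{-2}$, and \eqref{HJ} has a real-analytic solution with
\begin{equation}\label{West}
\|W_v/\dot X\|+\|W_{\psi_1}\|=O(\Omega^{-1}),\qquad\|W_{\psi_1}-W^1_{\psi_1}\|=O(\Omega^{-3}).
\end{equation}
The constant $E_1=O(\Omega^{-2})$ is continuous in $\Omega$, so all large $E$ occur. The graph extends analytically over $\psi_2=-\pi$, and \eqref{vel} holds on it. Backward trajectories on the graph eventually stay $O(\Omega^{-1})$-close to $\psi_2=-\pi$, $\dot\psi_2=0$. Hence the graph is a part of $W^u(\gamma_E)$.

By reversibility, $-W(-v,-\psi_1)$ describes $W^s(\gamma_E)$. Let $D=W(v,\psi_1)+W(-v,-\psi_1)$. Subtracting the two Hamilton--Jacobi equations we get
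\begin{equation}\label{transp}
\bigl(1+O(\Omega^{-1})\bigr)D_v+\bigl(\Omega+\kappa\dot X+O(\Omega^{-1})\bigr)D_{\psi_1}=0 .
\end{equation}
We count the zeros of $D_{\psi_1}$ on the cylinder $v=is$, $|s|\le\pi/2-2L/\Omega$, $\psi_1\in\mathbb T$. The contribution of $W^1$ to $D$ is
\[
M\cos\bigl(\psi_1-\Omega v-\kappa X(v)\bigr),\qquad M=\int e^{i(\Omega s+\kappa X(s))}ds,
\]
where the path runs from $\infty e^{3\pi i/4}$ through $0$ to $\infty e^{\pi i/4}$. The function $e^{iX/2}$ has a simple zero at $i\pi/2$, and $2\kappa\notin\mathbb Z$. So Hankel's formula gives $|M|\asymp\Omega^{-1-2\kappa}e^{-\pi\Omega/2}$. In view of \eqref{West}, on the two boundary circles $D_{\psi_1}$ is dominated by terms of size $\asymp\Omega^{-1}$, proportional to $e^{i\psi_1}$ and $e^{-i\psi_1}$ respectively. The winding numbers differ by two.

Locally $D=\Upsilon(\phi)$, where $\Upsilon$ is holomorphic and $\phi$ is a solution of \eqref{transp} with $\phi_{\psi_1}\ne0$. The equation shows that $\Im(\phi_s/\phi_{\psi_1})<0$, so the functions $\phi$ are consistently oriented charts on the cylinder. Hence the zeros of $D_{\psi_1}=\Upsilon'(\phi)\phi_{\psi_1}$ are isolated, and there are two of them counted with multiplicity. Since $D(0,\cdot)$ is even, they lie at $v=0$, $\psi_1\in\{0,\pi\}$, and both are simple. The first one gives $\Gamma_E$.
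\end{proof}

\subsection{Complex singularities}

Since the entries of $A$ are positive, the motion in imaginary time obeys a comparison principle. For $v\in[0,\infty)^2$ let $\chi(s;v)$ solve
\[
\chi''=A\,(\sinh\chi_1,\ \eta\sinh\chi_2),\qquad\chi(0)=0,\quad\chi'(0)=v,
\]
and let $\rho_*(v)$ be its blow-up time.

\begin{lemma}\label{Le:comp}
(a) If a real trajectory has $|\dot\psi_j(0)|\le v_j$ for $j=1,2$, then it continues to $t=is$ for $|s|<\rho_*(v)$.

(b) If at some $s>0$ all four components of $(\chi,\chi')$ are smaller for $v$ than for $v^0$, then $\rho_*(v)>\rho_*(v^0)$.

(c) If $|v|=\max v_j$ is large, then $\rho_*(v)=(2\log|v|+O(1))/|v|$.
\end{lemma}

\begin{proof}
We have $|\Im\sin\psi_j|\le\sinh|\Im\psi_j|$. Comparing the integral equations we get $|\Im\psi_j(is)|\le\chi_j(|s|;v)$, which implies (a). In (b) the inequalities survive if the solution for $v^0$ is evaluated at a slightly earlier time, and they then persist for all later times. For (c) we bound $\max\chi_j$ from both sides by solutions of scalar equations $\chi''=C\sinh\chi$. These blow up at the time $\int_0^\infty(|v|^2+2C(\cosh\chi-1))^{-1/2}d\chi$.
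\end{proof}

Let $v^0$ be the velocity $\dot\psi$ at $\Gamma_E(0)$ and put $\rho(E)=\rho_*(v^0)$. Then \eqref{rho} holds, and $\psi(is)=i\chi(s;v^0)$ on $\Gamma_E$. We fix an exponent $0<\theta<\min\{1,2-2\beta\}$.

\begin{proposition}\label{Pro:sing}
Let $E$ be large.

(a) The trajectory of every point of $\gamma_E\cup\Gamma_E\cup\Gamma_E'$ other than $\Gamma_E(0)$ continues in imaginary time beyond $\pm i\rho(E)$.

(b) There are holomorphic functions $t_*,g_*$ on a complex ball $\mc B$ centred at $\Gamma_E(0)$, with $t_*(\Gamma_E(0))=i\rho(E)$, such that along $\Phi_h^t(x)$, $x\in\mc B$,
\begin{equation}\label{sing}
e^{-i\psi_1}=-\frac{4}{a_1\tau^2}\bigl(1+O(|\tau|^\theta)\bigr),\qquad g:=\psi_2-\beta\psi_1=g_*(x)+O(|\tau|^\theta).
\end{equation}
Here $\tau=t-t_*(x)$ lies in a sector $|\arg i\tau|\le3\pi/4$, $|\tau|\le\tau_0$, and the estimates can be differentiated.
\end{proposition}

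\begin{proof}
(a) We first check that $|\dot\psi_j(t)|<v_j^0$ on $\Gamma_E$ for $t\ne0$; then Lemma~\ref{Le:comp} applies. For $|\psi_2|\ge1$ this follows from \eqref{vel}. Otherwise let $t>0$, which is sufficient by symmetry. We have $v^0-\dot\psi(t)=A(I_1,\eta I_2)$ with $I_j=\int_0^t\sin\psi_j$, and $I_2\ge ct^2$. If $t\le1/\Omega$, then $I_1>0$. If $t\ge1/\Omega$, integration by parts gives
\[
I_1=\frac{1-\cos\psi_1}{\dot\psi_1}+\int_0^t\frac{(1-\cos\psi_1)\ddot\psi_1}{\dot\psi_1^2}\ge-Ct\Omega^{-2}.
\]
In both cases the components of $v^0-\dot\psi(t)$ are positive.

On $\gamma_E\cup\Gamma'_E$ the velocities are bounded by $\tilde v=v^0+(-\kappa,C/\Omega)$. Up to the time $s_1=\frac32\Omega^{-1}\log\Omega$, the solutions for $v^0$ and $\tilde v$ both satisfy $\chi=(\Omega s,0)+o(1)$. Their difference $d$ solves $d''=A(m_1d_1,m_2d_2)$ with $m_1\asymp e^{\Omega s}$, $m_2\asymp1$ and $d'(0)=(\kappa,-C/\Omega)$. Since $\int_0^{s_1}sm_1\,ds=o(1)$, we get $d=s\,((\kappa,0)+o(1))$ and hence $d_j''\ge cse^{\Omega s}$. Integrating, we see that $d(s_1)$ and $d'(s_1)$ have positive components. So Lemma~\ref{Le:comp} applies again.

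(b) For $v=v^0$ we have $\chi_1'^2\ge a_1e^{\chi_1}$, and therefore $e^{\chi_1}\le C(\rho-s)^{-2}$. The function $G=\chi_2-\beta\chi_1$ satisfies $G''=(1-\kappa\beta)\sinh\chi_2\ge0$ and $G'(0)=-\beta\Omega+O(1)$. As long as $G\le0$,
\[
G(s)\le G'(0)s+C\int_0^s(s-s')(\rho-s')^{-2\beta}ds'\le s\bigl(G'(0)+C'\rho^{1-2\beta}\bigr)<0 .
\]
So $G$ is negative and convex on $(0,\rho)$. Thus it is bounded, and $\chi_1\to\infty$ as $s\to\rho$.

Put $q^2=-4e^{i\psi_1}/a_1$ and $\mathsf e=\frac12\dot\psi_1^2+2q^{-2}$. While $g$ is bounded and $q$ is small,
\[
\dot q^2=1-\tfrac12q^2\mathsf e,\qquad d\mathsf e/dq=O(|q|^{-1-2\beta}),\qquad\ddot g=O(|q|^{-2\beta}).
\]
Along $\Gamma_E(is)$ these relations show that $q$, $q^2\mathsf e$ and $q\dot g$ tend to zero. We choose the sign of $q$ so that $\dot q\to1$. At a fixed time slightly below $i\rho$, the three quantities are then small for all $x$ in a small ball $\mc B$. Now we take $q$ as the independent variable and integrate over the sector $|\arg iq|\le\pi$, along an arc and then along radii towards zero. The quantities remain small, and $q^2\mathsf e$ and $q\dot g$ are $O(|q|^\theta)$. Hence $t=t_*+q(1+O(|q|^\theta))$ and $g=g_*+O(|q|^\theta)$ uniformly in $x$. This implies \eqref{sing}, and Cauchy estimates bound the derivatives.
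\end{proof}

By compactness there are $\sigma>\rho(E)$ and a compact real neighbourhood $\mc Q$ of
\[
\gamma_E\cup\Gamma'_E\cup\{\Gamma_E(t):|t|\ge1/4\}
\]
on which $\Phi_h^{is}$ is defined for $|s|\le\sigma$. We shrink $\mc B$ so that $\sup\Im t_*<\sigma$ and $|\Re t_*|<1/8$. We may also assume that $\Phi_h^t(x)$ has no singularity other than $t_*$ in the rectangle $|\Re t|\le2$, $0\le\Im t\le\Im t_*$. The same $\mc B$, $\mc Q$ and $\sigma$ serve for all nearby energies.

\subsection{Two families of periodic orbits}

Near a family of hyperbolic periodic orbits of an analytic Hamiltonian with two degrees of freedom, the Birkhoff normal form converges and depends analytically on parameters \cite{Mos56}. So there are symplectic \emph{Moser coordinates} $(\varphi_1,\mc A,u,s)$, with $\varphi_1\in\mathbb T$ and $u$ the expanding variable, in which the Hamiltonian depends on $\mc A$ and $w=us$ only. If the multipliers are negative, we pass to a double cover.

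On the section $\varphi_1=0$ the return map is $(u,s)\mapsto(\lambda u,s/\lambda)$, where $\log\lambda=-2\pi\partial_w\mc A(E,w)$. The return time is $T=2\pi\partial_E\mc A(E,w)$. For $\gamma_E$ we get $\partial_wT=-\lambda'/\lambda\ne0$ at $w=0$. Consequently, a trajectory which starts with $s=s_0+o(1)$ and reaches $u=u_0+o(1)$ after $n\to\infty$ turns, where $u_0s_0\ne0$, spends the time
\begin{equation}\label{time}
nT(E)+B(E)\,n\lambda(E)^{-n}(1+o(1)),\qquad B=u_0s_0\,\partial_wT\ne0 .
\end{equation}

\begin{lemma}\label{Le:two}
On some interval of energies there are two families $\gamma^1,\gamma^2\subset\operatorname{int}\mc Q$ of $\mc R$-symmetric hyperbolic periodic orbits, with non-zero homology classes $m^1,m^2\in\mathbb Z^2$, whose frequencies satisfy
\begin{equation}\label{wr}
\Omega_1'\,\Omega_2'\,(\Omega_1'\Omega_2''-\Omega_1''\Omega_2')\ne0 .
\end{equation}
For all $i,j\in\{1,2\}$ there is a transversal connecting orbit from $\gamma^i$ to $\gamma^j$ which is in $\mc B$ at $t=0$ and in $\operatorname{int}\mc Q$ for $|t|\ge1/2$.
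\end{lemma}

\begin{proof}
We use the symbolic description of the trajectories near $\gamma_E\cup\Gamma_E\cup\Gamma'_E$ \cite{Shi67}. Let $\gamma^1=\gamma_E$. Let $\gamma^2$ be the periodic orbit which follows $\Gamma'_E$ once and then makes a large number $n$ of turns near $\gamma_E$. It is symmetric by uniqueness. We choose connecting orbits which follow $\Gamma_E$ exactly once.

By \eqref{time}, the period $T^{(n)}$ of $\gamma^2$ satisfies
\[
T/T^{(n)}=(n+\Delta(E))^{-1}-(B/T)\,n^{-1}\lambda^{-n}(1+o(1))
\]
with $\Delta$ independent of $n$. Fix three nearby energies $E_j$ and non-zero numbers $d_j$ such that $\sum d_j=\sum d_jT(E_j)=0$. If $1$, $1/T$ and $1/T^{(n)}$ are linearly dependent, then $\sum d_j(T/T^{(n)})(E_j)=0$. This is impossible for large $n$. Indeed, the part which is rational in $n$ either dominates or vanishes identically, and the three numbers $\lambda(E_j)$ are distinct. So the analytic functions $1,\Omega_1,\Omega_2$ are independent, and \eqref{wr} holds on a subinterval.
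\end{proof}

\section{Interpolating flows near a complex singularity}\label{Se:int}

The substitution $J\mapsto J-\frac\e2\partial_\psi\hat h$, applied to all three momenta, transforms $\widehat T_\e$ into a symmetric composition $F$ of a half-kick, a free motion and a half-kick. We use the symplectic variables
\[
\psi,\qquad p=J-J_3\mathbf c,\qquad y=\psi_3+\langle\mathbf c,\psi\rangle,\qquad I=J_3 .
\]
The map $F$ is exact symplectic and has the reversor $\mc R(\psi,p,y,I)=(-\psi,p,-y,I)$. The four-dimensional map is included as the case $\mu=0$. In this case $y$, $I$ and all conditions on them are to be ignored.

\subsection{Interpolation on large complex domains}

Let $N\in\mathbb N$ and let $\mc I$ be a compact interval on which $e^{ik\omega}\ne1$ for $1\le k\le N$. For $R\ge1$ we define a complex domain and a norm by
\[
\mc D_R=\{|p|\le R,\ e^{|\Im\psi_j|}\le R^2\ (j=1,2,3),\ \operatorname{dist}(I,\e^{-1}\mc I)\le R\},
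\]
\[
|(\delta\psi,\delta p,\delta y,\delta I)|_R=|\delta\psi|+|\delta y|+R^{-1}(|\delta p|+|\delta I|).
\]

\begin{lemma}\label{Le:av}
There are a real-analytic symplectic map $\mc C$ commuting with $\mc R$ and an $\mc R$-invariant real-analytic function $H(x,\e I;\e)$ with the following properties on $\mc D_R$, uniformly for $1\le R\le c_N/\e$. We have $H=h+O(\e^2R^4)$. The map $\mc F=\mc C^{-1}F\mc C$ differs from the time-$\e$ map $f$ of $H+\frac12I^2$ by $O((\e R)^N)$ in the norm $|\cdot|_R$. In the variables $(\psi,\e p,y,\e I)$,
\begin{equation}\label{C}
\mc C=\Id+\e^2(B_+e^{i\psi_3}+B_-e^{-i\psi_3})+O(\e^4e^{2|\Im\psi_3|}),
\end{equation}
where $B_\pm$ are bounded, holomorphic and independent of $y$. If $\mu=0$, then $\mc C=\Id$.
\end{lemma}

\begin{proof}
Use $P=\e p$ and $\omega=\e I$ as momenta. Consider polynomials in $P$ (of weight one) and $\e^2e^{\pm i\psi_j}$ (of weight two) with coefficients holomorphic in $\omega$. The Poisson bracket of terms of weights $j$ and $l$ has weight at least $j+l-1$. Let $\mathsf S^t$ be the flow of $\omega^2/2$. By the Campbell--Hausdorff formula, $\mathsf S^{-1/2}F\mathsf S^{-1/2}$ is formally the time-one map of an $\mc R$-even series which starts with weight two.

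We remove the $y$-dependent terms $G$ of weights $2,\dots,N+1$ successively. To do this we conjugate by the time-one maps of Hamiltonians $Y$ with $Y\circ\mathsf S^{1/2}-Y\circ\mathsf S^{-1/2}=G$. The divisors $2\sin(k\omega/2)$ do not vanish. Each $Y$ is $\mc R$-odd, so its flow commutes with $\mc R$. The remaining terms of these weights form $\e^2H$, which commutes with $\omega^2/2$. There is no term of weight three: those without $\mu$ vanish by the symmetry of the composition, and those with $\mu$ contain both factors $\e^2e^{\pm i\psi_3}$.

On $\mc D_R$ a term of weight $j$ generates a vector field of norm $O((\e R)^{j-1})$, so Taylor's formula bounds the remainder. Taylor's formula in $\mu$ gives \eqref{C}.
\end{proof}

For $\mu=0$ the function $H$ is the usual interpolating Hamiltonian of \cite{BG94,GV18}.

In the rest of the paper constants may depend on $N$, \emph{except for those which appear as exponents of $\e$}. We call a quantity \emph{negligible} if it is $O(\e^M)$, where $M\to\infty$ as $N\to\infty$. The sign $\approx$ means equality up to a negligible term. The number $N$ is fixed last, and then $\e\to0$.

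Fix $\omega=\e I_0\in\mc I$. Let $\Phi^t$ be the flow of $H+\frac12(I-I_0)^2$ and let $\mathsf R$ be the rotation $y\mapsto y+\omega$. These maps commute, preserve $H$ and $I$, and satisfy $f=\mathsf R\Phi^\e$. We consider points
\[
\zeta=(x,y,I),\qquad x\in\mc B,\quad|I-I_0|\le1 .
\]
At the time $t=t_*(x)+\tau$ we measure distances in the norm $|\cdot|_R$ with $R=C/|\tau|$.

\begin{lemma}\label{Le:var}
Let $t$ belong to the rectangle or the sector of Section~\ref{Se:flow}, with $|\tau|\ge C\e$. Then
\[
\Phi^t\zeta=\bigl(\Phi_h^tx,\ y+(I-I_0)t,\ I\bigr)+O(\e^2|\tau|^{-2}).
\]
Between two such times $t$ and $t'$, the distance to a neighbouring trajectory grows at most by the factor $C\max\{|\tau/\tau'|,|\tau'/\tau|^2\}$, as long as it stays below $1/\log(1/\e)$.
\end{lemma}

\begin{proof}
Only small $\tau$ need attention. By \eqref{sing}, the leading part of the variational equations is $\delta\ddot\psi_1=2\tau^{-2}\delta\psi_1$, $\delta\ddot g=\delta\ddot y=0$. We use $\log\tau$ as time and multiply the velocities by $\tau$. The system then has a constant diagonalisable matrix with eigenvalues $-1,0,1,2$. The remaining coefficients are bounded by a multiple of the sum of $|\tau|^\theta$, $\e^2|\tau|^{-2}$ and the distance between the trajectories. Their integrals along arcs and radii are bounded, so Gronwall's inequality gives the growth factor. The vector fields of $H$ and $h$ differ by $O(\e^2|\tau|^{-3})$. Variation of constants and a continuity argument then give the first estimate.
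\end{proof}

\subsection{The semistandard map}

Near the singularity the map is governed by Lazutkin's equation
\begin{equation}\label{ssm}
\Delta^2U(z):=U(z+1)-2U(z)+U(z-1)=e^{U(z)} .
\end{equation}
We use the following known result; see \cite{Laz84,Laz92,Gel99,GL01}. The inequality $\Theta\ne0$ is due to Suris \cite{Sur94}.

\begin{theorem}\label{Thm:ssm}
Equation \eqref{ssm} has a holomorphic solution $U^-=-\log(z^2/2)+O(z^{-2})$, where $z\to\infty$ in any closed sector which omits the positive real axis. Let $U^+(z)=U^-(-z)$, with the logarithms chosen to agree in the lower half-plane, and let $d=U^--U^+$. If $\Im z\to-\infty$ and $\Re z$ is bounded, then $d=O(z^2e^{-2\pi iz})$ and
\[
\mc W(z):=\dot U^+(z)\,d(z+1)-\dot U^+(z+1)\,d(z)=(\Theta+o(1))e^{-2\pi iz},\qquad\Theta\ne0 .
\]
\end{theorem}

The third angle requires one more constant. For $0<\omega<2\pi$ let
\begin{equation}\label{M}
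\mc M(\omega)=\lim_{D\to\infty}\Bigl(\int_{-\infty-iD}^{-iD}e^{i\omega z+\nu U^-}dz+\int_{-iD}^{\infty-iD}e^{i\omega z+\nu U^+}dz\Bigr).
\end{equation}
The limit exists because the derivative in $D$ is $O(D^2e^{(\omega-2\pi)D})$. Turning the ends of the paths into the upper half-plane, we see that $\mc M$ is analytic. Since $e^{\nu U^\pm}=(2/z^2)^\nu+O(z^{-2})$, Hankel's formula gives $\mc M=c\,\omega^{2\nu-1}+O(1)$ as $\omega\to0$, with $c\ne0$. So the zeros of $\mc M$ are isolated. We fix a compact interval
\begin{equation}\label{I0}
\mc I_0\subset\bigl(\tfrac{2\pi}3(1+2\nu),\pi\bigr)
\end{equation}
on which $\mc M\ne0$ and $e^{ik\omega}\ne1$ for $1\le k\le30$. Once $N$ is chosen, we take $\mc I\subset\mc I_0$.

\subsection{Passage near the singularity}

Let $n_0=[1/\e]$, $|\Re t|\le1/2$ and $\Im t\ge0$. The map
\[
\mc P_t=\bigl(\mathsf R^{n_0}\Phi^{t+n_0\e}\bigr)^{-1}\circ\mc C^{-1}F^{2n_0}\mc C\circ\mathsf R^{-n_0}\Phi^{t-n_0\e}
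\]
would be the identity if the interpolation were exact. We put $z=(t-t_*(x))/\e$ and call $D=-\Im z$ the \emph{depth}.

\begin{proposition}\label{Pro:pass}
There are a small $\delta>0$ and a constant $C_*$, both independent of $N$, such that the following holds uniformly for $x\in\mc B$, $|\Im y|\le1$ and $|I-I_0|\le1$.

(a) If $e^{-2\pi D}\le\e^{3+\delta}$, then $\mc P_t(\zeta)$ is holomorphic in $(t,\zeta)$ and $\mc P_t-\Id=O(\e^{1+\delta/2})$.

(b) If $D\ge C_*\log(1/\e)$, then $\mc P_t-\Id=O(\e^{30})$.

(c) If $\e^{3+3\delta}\le e^{-2\pi D}\le\e^{3+\delta}$ and $I=I_0$, then
\[
H\circ\mc P_t-H=\e^{-2}e^{-2\pi iz}(\Theta_1+o(1)),\qquad
I\circ\mc P_t-I=\e^{1-2\nu}e^{i(y-\omega z)}(\Theta_2+o(1)).
\]
Here $\Theta_1=-\Theta/a_1$, and $\Theta_2$ is a non-zero constant multiple of $\mu\,e^{-ic_2g_*(x)}\mc M(\omega)$.
\end{proposition}

\begin{proof}
Let $\e_1=\e^{2-2\nu}$ and $r=[\e^{-\delta_1}]$, where $\delta_1\ll\delta$. The exponents of $r$ below do not depend on $\delta_1$ or $N$.

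\smallskip\emph{Step 1: localisation.} By Lemmas~\ref{Le:av} and~\ref{Le:var}, we can replace $\mc F$ by $f$ with a negligible error wherever $|\tau|\ge\e r/2$. Thus $\mc P_t\approx\Id$ for $D\ge r/2$. For $D\le r$ and $|\Re z|\le2$ we put $t_0=t_*-i\e r$ and define $w(z,y)$ by
\[
\Phi^{t_0}\zeta+w=\bigl(\mathsf R^r\Phi^{t+r\e-t_0}\bigr)^{-1}\mc C^{-1}F^{2r}\mc C\,\mathsf R^{-r}\Phi^{t-r\e}\zeta .
\]
We measure $w$ in the norm at the time $t_0$. In Step~2 we check that $w$ is defined for $D\ge D_1=C_1\log r$, and that the passage amplifies errors by at most $r^C$. It follows that for $|\Im y|\le1$
\begin{equation}\label{per}
w(z+1,y+\omega)\approx w(z,y),\qquad\text{and}\qquad w\approx0\ \text{ if }D\ge r/2 .
\end{equation}
If $|w|\le\e^3$, then Lemma~\ref{Le:var} also gives
\begin{equation}\label{out}
\mc P_t\zeta\approx\Phi^{-t_0}(\Phi^{t_0}\zeta+w)=\zeta+O(\e^{-2}|w|).
\end{equation}
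In the same way $\mc P_{t+j\e}\mathsf R^j\approx\mathsf R^j\mc P_t$. So it is sufficient to consider $|\Re z|\le1$.

\smallskip\emph{Step 2: matching.} Let $U=\log(-\frac12a_1\e^2e^{-i\psi_1})$. Along an orbit of $F$ on which $g$ is bounded and $|e^{-i\psi_1}|\ge1$,
\begin{equation}\label{rec}
(\Delta^2U-e^U,\ \Delta^2g,\ \Delta^2y)=\e^2\,O\bigl(|e^{-i\psi_1}|^\beta+e^{|\Im\psi_3|}\bigr).
\end{equation}
Let $(\tilde U,\tilde g,\tilde y)(z)$ be the values of these variables at $\Phi^{t_*+\e z}\zeta$, and let $y_*=y+(I-I_0)t_*$. This trajectory depends on $y$ only by a translation, so we may apply Lemma~\ref{Le:av} with a real $y$. We find that for $(\tilde U,\tilde g,\tilde y)$ the left-hand side of \eqref{rec} is $O(|z|^{-2}|\e z|^\theta+|z|^{-N})$.

By \eqref{sing} and Lemma~\ref{Le:var}, the vector $\mathbf e=(\tilde U-U^-,\tilde g-g_*,\tilde y-y_*)$ is $O(|z|^{-2}+|\e z|^\theta)$ for $\Re z\le-r/2$, in the norm $|\mathbf e(z)|+|z|\,|\mathbf e(z+1)-\mathbf e(z)|$. The homogeneous equations for its components are $\Delta^2\mathbf e=(2+o(1))z^{-2}\mathbf e$ and $\Delta^2\mathbf e=0$. As in Lemma~\ref{Le:var}, their exponents are at least $-1$. So on the way from $z$ to a point $z'$ on its right, the norm of a solution grows at most by $C|z/z'|^{3/2}$. Starting from $\Re z=-\e^{-\theta/4}$, we obtain $\mathbf e=O(\e^{\theta/8})$ for $-3r\le\Re z\le-r/2$. By the same argument this estimate holds for $r/2\le\Re z\le3r$, with $U^+$ in place of $U^-$.

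Now let $D_1\le D\le r$ with $C_1$ large. The linearisation of \eqref{ssm} has a coefficient $O(|z|^{-2})$, so $O(r)$ steps amplify errors by at most $r^C$. Theorem~\ref{Thm:ssm} then gives
\begin{equation}\label{diff}
U^--U^+=O(r^Ce^{-2\pi D})\qquad\text{for }|\Re z|\le3r .
\end{equation}
Suppose that $\e_1e^{|\Im y|}\le r^{-C_1}$. The orbit of $F$ in the definition of $w$, indexed by $|j|\le2r$, satisfies
\begin{equation}\label{match}
(U_j,g_j,y_j)=(U^-(z+j),\,g_*,\,y_*+j\omega)+O\bigl(r^C(\e^{\theta/8}+\e_1e^{|\Im y|})\bigr).
\end{equation}
This follows by induction from \eqref{C} and \eqref{rec}, because
\begin{equation}\label{psi3}
\e^2e^{i\psi_3}=\e_1(-a_1/2)^{-\nu}e^{-ic_2g}e^{iy+\nu U}.
\end{equation}
At $j=r$ the orbit is therefore $O(1/r)$-close to $\mathsf R^r\Phi^{t+r\e}\zeta$. So $w$ is holomorphic and $|w|\le1$ on this domain.

\smallskip\emph{Step 3: Fourier expansion.} Write $w=\sum w_k(z)e^{iky}$. The width of the strip in $y$ gives $|w_k|\le(\e_1r^{C_1})^{|k|}$. Let $\omega_k\in(0,2\pi]$ be congruent to $k\omega$ modulo $2\pi$. We apply Cauchy's formula with the kernel
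\[
\frac{e^{i\omega_k(z'-z)}}{e^{2\pi i(z'-z)}-1}
\]
on the rectangle $|\Re(z'-z)|\le\frac12$, $D_1\le-\Im z'\le r$. The kernel is bounded away from its pole. By \eqref{per}, only the upper side makes a non-negligible contribution. Expanding the kernel there, we get for $D\ge D_1+1$
\begin{equation}\label{four}
w_k(z)\approx\sum_{l\ge0}w_{kl}e^{-i(\omega_k+2\pi l)z},\qquad
|w_{kl}|\le e^{(\omega_k+2\pi l)D_1}\sup|w_k| .
\end{equation}
Since $\omega_1=\omega<\pi<\omega_{-1}$, we conclude that for $|\Im y|\le1$
\[
|w|\le r^C\bigl(e^{-2\pi D}+\e_1e^{-\omega D}+\e_1^2\bigr).
\]
By \eqref{I0} and $\nu<1/4$ we have $3<2-2\nu+3\omega/2\pi<4-4\nu$. So if $\delta$ is small, then in the range of (c) each of the three terms exceeds the next one by a fixed power of $\e$. Together with \eqref{out} this proves (a). To get (b), we use \eqref{four} for $|k|\le30$, where $\omega_k$ is bounded from below on $\mc I_0$, and the direct bound for $|k|>30$.

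\smallskip\emph{Step 4: the leading coefficients.} Let $\Delta H$ and $\Delta I$ be the increments of $H$ and $I$ between $\Phi^{t_0}\zeta$ and $\Phi^{t_0}\zeta+w$. Step~3 applies to the bounded functions $\e^2\Delta H$ and $\e\Delta I$. For real $y$, \eqref{C} and \eqref{psi3} give $\e\Delta I=O(\e_1r^C)$. So the terms of $\e\Delta I$ with $k=0$ have an additional factor $\e_1$. In the range of (c), therefore, $\e^2\Delta H$ is determined by its coefficient with $(k,l)=(0,0)$, and $\e\Delta I$ by that with $(k,l)=(1,0)$. We compute these coefficients for real $y$ at the depth $D_2=C_2\log r$, where $C_2\gg C_1$.

To first order, $\Delta H$ is the symplectic product of the vector field of $H$ with the displacement of the orbit at $j=r$. For two variations $\xi_j,\xi'_j$ of the angles $\psi_j$ along an orbit, this product equals $\e^{-1}(\langle\xi_j,A^{-1}\xi'_{j+1}\rangle-\langle\xi_{j+1},A^{-1}\xi'_j\rangle)$. By Step~2, the two variations are $i\e^{-1}\dot U^+\cdot(1,\beta)$ and $i(U^--U^+)\cdot(1,\beta)$, up to the errors found there. Since $A^{-1}(1,\beta)=(1/a_1,0)$,
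\[
\e^2\Delta H=-a_1^{-1}\mc W(z+r)+O\bigl(r^C(e^{-4\pi D_2}+\e^{\theta/8})\bigr).
\]
The Wronskian $\mc W$ changes by $O(|U^--U^+|^2)$ in one step, so we can replace $z+r$ by $z$. The error is $o(e^{-2\pi D_2})$ if $C_2$ is large and $\delta_1$ is small. So the first coefficient is $\Theta_1+o(1)$.

For the second one take a smooth function $\varpi$ which is supported in $(-2,2)$ and equals $1$ near $[-1,1]$, and put $\varpi_j=\varpi(j/r)$. Let $I_j$ and $I'_j$ be the values of $I$ and $I\circ\mc C^{-1}$ along the orbit. On each of the intervals $r\le\pm j\le2r$ the value $I_j'$ is constant up to a negligible error. Hence $\Delta I\approx\sum(\varpi_{j-1}-\varpi_j)I'_j$.

In the next computation we drop errors $O(\e_1r^C(e^{-2\pi D_2}+\e^{\theta/8}+\e^{4\nu}))$, which are $o(\e_1e^{-\omega D_2})$. By \eqref{C} and \eqref{diff}--\eqref{psi3}, on those intervals $\e(I_j-I_j')=\e_1e^{i(y+j\omega)}G(z+j)$, where $G^{(m)}=O(r^{-m})$ for every $m$. Repeated summation by parts shows that we can replace $I_j'$ by $I_j$. Therefore
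\begin{align*}
\e\Delta I&=\e\sum\varpi_j(I_{j+1}-I_j)=-\frac{\mu\e^2}2\sum(\varpi_{j-1}+\varpi_j)\sin\psi_{3,j}\\
&=\mathrm{const}\cdot\mu\,\e_1e^{-ic_2g_*}e^{iy}\Bigl(\sum_{j<0}e^{ij\omega+\nu U^-(z+j)}+\sum_{j\ge0}e^{ij\omega+\nu U^+(z+j)}\Bigr).
\end{align*}
In the last line we used \eqref{diff} and removed the cut-off, again by summation by parts. Multiplying by $e^{i\omega z}$ and integrating from $-iD_2$ to $1-iD_2$, we obtain the integrals in \eqref{M}. So the second coefficient is $\e_1(\Theta_2+o(1))$.
\end{proof}

\section{The four-dimensional map: drift of the adiabatic invariant}\label{Se:4D}

In this section $\mu=0$. We first construct an adiabatic invariant whose accuracy is determined by the strip of analyticity. Related upper bounds are given in \cite{FS90} for the splitting of separatrices and in \cite{TZ10} for flows with a fast phase.

\subsection{An exponentially accurate invariant}

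\begin{lemma}\label{Le:curve}
Let $\Phi_h^{is}$ be defined for $|s|\le\sigma$ on a compact real set $K$. For every $x\in K$ there is a real-analytic curve $Z_x(t)=\Phi^t(x+v(t))$, defined for $|\Re t|\le3\e$ and $|\Im t|\le\sigma$, such that $v(0)=0$, $v\approx0$ and $Z_x(t+\e)=F(Z_x(t))$.
\end{lemma}

\begin{proof}
Let $\ell=[-i\sigma_1,i\sigma_1]$ with $\sigma_1$ slightly larger than $\sigma$. The invariance equation has the form
\begin{equation}\label{inv}
v(t+\e)-v(t)=G(t,v(t)),
\end{equation}
where $G$ is holomorphic and negligible in a fixed neighbourhood of $\ell\times\{0\}$. Suppose that $g\in C^{1/2}(\ell)$ vanishes at the ends of $\ell$, and let
\[
v(t)=\frac1{2i\e}\int_\ell g(t')\cot\frac{\pi(t'-t)}\e\,dt',\qquad0<\Re t<\e .
\]
By the Plemelj--Privalov theorem, $v$ is H\"older up to the boundary, with norm at most $\e^{-C}\|g\|$, and $v(t+\e)-v(t)=g(t)$ on $\ell$. For a general $g$ we first subtract an affine function, for which the equation has a quadratic solution. We normalise by $v(0)=0$. The contraction principle now solves \eqref{inv} on $\ell$. By Morera's theorem, the equation continues $v$ analytically across the sides of the strip.
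\end{proof}

Let $S$ be the generating function of $F$,
\[
S(\psi,\bar\psi)=\tfrac1{2\e}\langle A^{-1}(\bar\psi-\psi),\bar\psi-\psi\rangle-\tfrac\e2\bigl(V(\psi)+V(\bar\psi)\bigr).
\]
If a curve $Z=(\psi,p)$ satisfies $Z(t+\e)=F(Z(t))$, then
\[
\mc E[Z]=\frac1\e\Bigl(\int_t^{t+\e}p\,d\psi-S(\psi(t),\psi(t+\e))\Bigr)
\]
does not depend on $t$. We put $\mc E(x)=\mc E[Z_x]$. Clearly $\mc E=h+O(\e)$.

\begin{lemma}\label{Le:lobe}
Let $\tilde Z=\Phi^t(x+\tilde v(t))$ be another real-analytic invariant curve with $\tilde v(0)=0$. Suppose that $\tilde v=O(\e)$ for $|\Re t|\le2\e$ and $|\Im t|\le\e L$, where $c\le\e L\le\sigma$. Put $w(z)=(\tilde v-v)(\e z)$. Then
\[
\mc E(x)-\mc E[\tilde Z]=2\Re\int_{iL}^{iL+1}dH(x)\,w(z)\,e^{2\pi iz}dz
\]
up to a negligible multiple of $e^{-2\pi L}$.
\end{lemma}

\begin{proof}
By \eqref{inv}, $|w(z+1)-w(z)|\le d\,|w(z)|$ with $d$ negligible. Let $|\Re z|\le\frac12$ and $|\Im z|\le L-1$. Since $w(0)=0$,
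\[
w(z)=\frac1{2i}\oint w(z')\bigl(\cot\pi(z'-z)-\cot\pi z'\bigr)dz',
\]
where the contour bounds the rectangle $|\Re(z'-z/2)|\le\frac12$, $|\Im z'|\le L$. On the contour the kernel is at most $C\exp\pi(|\Im z|-|\Im z'|-|\Im(z'-z)|)$. Let $m$ be the supremum of $|w|e^{-2\pi|\Im z|}$ over $|\Re z|\le1$. The vertical sides nearly cancel, and we get $m\le Ce^{-2\pi L}+CdLm$. Hence $m\le Ce^{-2\pi L}$. Expanding the kernel on the horizontal sides, we obtain for real $z$
\[
w(z)=2\Re\Bigl((e^{-2\pi iz}-1)\int_{iL}^{iL+1}w(z')e^{2\pi iz'}dz'\Bigr)
\]
with an error of the stated size.

The two curves have the same end points at $t=0$ and $t=\e$. So, up to terms quadratic in $w$, the difference $\mc E[\tilde Z]-\mc E[Z_x]$ is the mean over $[0,\e]$ of $\langle\dot\psi,\tilde p-p\rangle-\langle\dot p,\tilde\psi-\psi\rangle$. Since $\dot v\approx0$, this is the mean of $dH(x)w$, up to a negligible multiple of $m$.
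\end{proof}

Applying the lemma at the point $F(x)$ to the curve $Z_x(t+\e)$, we get the following bound.

\begin{corollary}\label{Co:quiet}
If $x,F(x)\in K$, then $|\mc E(F(x))-\mc E(x)|\le e^{-2\pi\sigma/\e}$.
\end{corollary}

This proves both lower bounds of Theorem~\ref{Thm4}. For the first one we restrict to a subinterval of $[E_-,E_+]$ on which $\rho$ is close to its maximum. By Proposition~\ref{Pro:sing}(a), the corollary applies on the corresponding part of a small $\mc U$, with $\sigma$ close to this maximum. For the second one we note that $|\dot\psi_j|^2\le\max\{a_1,a_3\}\langle Ap,p\rangle$, and apply Lemma~\ref{Le:comp} on $K=\{h\le E_-+1\}$.

From now on $K=\mc Q$.

\begin{proposition}[jump of the invariant]\label{Pro:jump}
For real $x$ near $\Gamma_E(0)$,
\[
\mc E(F^{n_0}x)-\mc E(F^{-n_0}x)=2\e^{-2}\Re\bigl((\Theta_1+o(1))\,e^{2\pi it_*(x)/\e}\bigr).
\]
\end{proposition}

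\begin{proof}
We apply Lemma~\ref{Le:lobe} at the point $F^{n_0}x$ to $\tilde Z=F^{2n_0}\circ Z_{F^{-n_0}x}$. We have $\mc E[\tilde Z]=\mc E(F^{-n_0}x)$ and $\tilde Z(t)\approx\Phi^{t+n_0\e}\mc P_t(x)$. Choose $L$ so that $e^{-2\pi D}=\e^{3+2\delta}$ on the line $\Im t=\e L$. Proposition~\ref{Pro:pass}(a) and complex conjugation give $w=O(\e^{1+\delta/2})$. On that line part (c) gives
\[
dH\,w=H(\mc P_tx)-H(x)+O(\e^2)=\e^{-2}e^{-2\pi i(t-t_*)/\e}(\Theta_1+o(1)),
\]
and the formula follows.
\end{proof}

\subsection{Poincar\'e sections and the choice of phases}

It remains to find a trajectory on which all the jumps are positive. We choose its itinerary one step at a time, in the spirit of \cite{Tre04}.

Take Moser coordinates for $H$ near $\gamma_E$. The symbols $E,T,\lambda,B$ now refer to $H$. The homoclinic orbit of $H$ near $\Gamma_E$ meets the section $\varphi_1=0$ at a point $(u,s)=(u_0(E),0)$ and later at a point $(0,s_0(E))$. By transversality, the transition map $(u,s)\mapsto(u',s')$ between neighbourhoods of these points has $\partial u'/\partial u\ne0$.

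Following \cite{GV18}, we project iterates of $F$ onto the section along $\Phi^t$. We also record the time $t$ of the crossing, which is $\e$ times the number of the iterate plus the time of flight. During a time $O(\log(1/\e))$, the variables $(u,s,E,t)$ evolve as they do for the flow, up to errors negligible in $C^1$.

Let $\ell=\e/\sqrt{\log(1/\e)}$. We call an arc \emph{admissible} if it is a graph over $|u|\le\ell$ on which
\[
|s-s_0(E)|\le C_0\ell,\qquad|ds/du|+|dt/du|\le C_0,\qquad|dE/du|\le\e .
\]
On such an arc $t$ is constant up to $o(\e)$, and $E$ is constant up to $o(\e^2)$.

Let $n\lambda^{-n}\asymp\e$, so that $n\asymp\log(1/\e)$ and $\lambda^{-n}=o(\ell)$. After $n$ turns, a part of an admissible arc becomes a graph over $|u-u_0|\le\e^{1/2}$, with $s=o(\ell)$ and slope $O(\e)$. If $C_0$ is large, the image of this graph under the transition map contains a new admissible arc. By \eqref{time}, the new value of the time is
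\[
t'=t+\Delta_0(E)+nT+Bn\lambda^{-n}+o(\e).
\]
During the transition the trajectory is $o(\e)$-close to $\Gamma_E$, and $t_*(\Gamma_E(t))=i\rho(E)-t$. So at an iterate $x$ near $\Gamma_E(0)$,
\[
e^{2\pi it_*(x)/\e}=e^{-2\pi\rho(E)/\e}\,e^{2\pi i(t'-\Delta_1(E))/\e}(1+o(1)).
\]
The times of flight $\Delta_0$ and $\Delta_1$ do not depend on $n$.

We claim that $n$ can be chosen so that $\e^{-1}(nT+Bn\lambda^{-n})$ is within $1/10$ of any prescribed value modulo one. Take $1\le q\le100$ such that $qT/\e$ is within $1/100$ of an integer, and let $n$ run over the multiples of $q$. By \eqref{lam}, the successive decrements of $\e^{-1}|B|n\lambda^{-n}$ have ratios between $0.999$ and a constant less than one. So more than a hundred consecutive decrements lie in $[0.03,0.09]$, and for these $n\lambda^{-n}\asymp\e$. In this range the phase moves in one direction, by steps between $0.02$ and $0.1$, and makes a full turn. This proves the claim.

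By Proposition~\ref{Pro:jump}, we can therefore make every jump larger than $|\Theta_1|\e^{-2}e^{-2\pi\rho(E)/\e}$. Between two jumps there are $O(\e^{-1}\log(1/\e))$ iterates in $\mc Q$. Their contribution is much smaller, by Corollary~\ref{Co:quiet} and $\sigma>\rho(E)$. We cover $[E_-,E_+]$ by finitely many short overlapping intervals, each with its own $\mc B$, $\mc Q$ and $\sigma$. Since $\mc E=h+O(\e)$, the trajectories defined by the nested arcs cross each interval in at most $\exp(2\pi\max\rho/\e)$ iterates, the maximum being taken over that interval. They remain $o(1)$-close to the orbits $\gamma_E\cup\Gamma_E$. This completes the proof of Theorem~\ref{Thm4}.

\section{The six-dimensional map: Arnold diffusion}\label{Se:6D}

\subsection{Avoiding resonances}

Let $\xi=(E,I)$, where $E$ is in a short interval given by Lemma~\ref{Le:two} and $\e I\in\mc I$. The orbits of that lemma persist for the Hamiltonian $H$ on the level $H=E$. We take Moser coordinates near $\gamma^i$, with $\e I$ as a parameter, and complete them to symplectic coordinates in dimension six by a correction to $y$. A turn around $\gamma^i$ with $\psi_3$ fixed adds $2\pi\langle\mathbf c,m^i\rangle$ to $y$. So the second angle is $\varphi_2=y-\langle\mathbf c,m^i\rangle\varphi_1$.

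We label the two actions by the value of $\xi$ on $\{us=0\}$. This gives a chart $\mc N_0$ in which
\begin{equation}\label{nf}
f(\varphi,\xi,u,s)=\bigl(\varphi+\alpha(\xi,us),\ \xi,\ e^{\Lambda(\xi,us)}u,\ e^{-\Lambda(\xi,us)}s\bigr),\qquad\Lambda\asymp\e .
\end{equation}
Since $H=h+O(\e^2)$ depends on $I$ through $\e I$, at $us=0$ we have
\begin{equation}\label{alpha}
\alpha_1=\e\,\Omega_i(E)+\e^3G_1,\qquad\alpha_2=\e I-\langle\mathbf c,m^i\rangle\alpha_1+\e^4G_2,
\end{equation}
where $G_1,G_2$ are bounded holomorphic functions of $(E,\e I)$. In particular $(\partial_\xi\alpha)^{-1}=O(1/\e)$. Since $\gamma^i\subset\operatorname{int}\mc Q$, the flow extends the chart to $|\Im\varphi_1|\le\sigma\Omega_i$. It also extends to any bounded range of $\Im\varphi_2$.

We can assume that in this chart $\mc R$ is the map $\mc R_0(\varphi,\xi,u,s)=(-\varphi,\xi,\pm s,\pm u)$. Indeed, the actions of a Birkhoff normal form are unique, so $\mc R$ preserves them. For one choice of the sign, $\mc R\mc R_0$ is then the time-one map of a function of the actions, and we conjugate by the time-$\frac12$ map.

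Let $K=\e^{-1.1}$. We say that $\xi$ is \emph{non-resonant} for $\gamma^i$ if
\[
|e^{i\langle k,\alpha(\xi,0)\rangle}-1|\ge\e^{20}\qquad\text{for }0<|k|\le K .
\]

\begin{lemma}\label{Le:line}
For every small $\e$ there is $E_*$ such that each point $(E_*,I)$ with $\e I\in\mc I$ is non-resonant for at least one of the two families.
\end{lemma}

\begin{proof}
We show that the unsuitable energies have measure $o(1)$. A resonance means that $\langle k,\alpha\rangle=2\pi l+O(\e^{20})$ for some $l\in\mathbb Z$. If $k_2=0$, then $\Omega_i(E)=2\pi l/(\e k_1)+O(\e^2)$. There are $O(\e K^2)$ relevant pairs $(k_1,l)$, so this excludes a set of measure $O(\e^{0.8})$.

If $k_2\ne0$, put $d=\langle\mathbf c,m^i\rangle-k_1/k_2$. By \eqref{H2}, $\e^{2.3}\le|d|\le CK$. The resonance takes the form
\[
I=\frac{2\pi l}{\e k_2}+d\,(\Omega_i(E)+\e^2G_1)-\e^3G_2+O(\e^{19}).
\]
Since $\e^3|d|=o(1)$, this gives $I=\iota(E)+O(\e^{19})$. Here $\iota$ is a monotone function on an interval, and $\iota^{(j)}=d\,\Omega_i^{(j)}+o(|d|)$ for $j=1,2$.

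If both families are resonant at the same point, then $\iota_1(E)-\iota_2(E)=O(\e^{19})$ for two such functions. By \eqref{wr}, and since the interval of energies is short, either the first or the second derivative of $\iota_1-\iota_2$ exceeds $c\e^{2.3}$ in absolute value throughout. So each pair excludes a set of measure $O(\e^8)$, and there are $O(K^6)=O(\e^{-6.6})$ pairs.
\end{proof}

\subsection{Normal forms}

Let $\varrho=\e^{22}$ and $\delta_0=\exp(-\e^{-1.05})$. Note that $\delta_0=o(e^{-C/\e})$ for every $C$.

\begin{lemma}\label{Le:nf}
Let $\xi_0$ be non-resonant for $\gamma^i$. On the domain $|\xi-\xi_0|,|u|,|s|\le\varrho$, with $\varphi$ in a slightly narrower strip, there is a real-analytic chart $\mc N\approx\mc N_0$ such that $\mc R\mc N=\mc N\mc R_0$. In this chart $\mc F$ differs by at most $\delta_0$ from a map \eqref{nf} whose functions $\alpha$ and $\Lambda$ are changed by negligible terms.
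\end{lemma}

\begin{proof}
We start on the domain of radius $2\varrho$ and use canonical actions. Write $\mc F=f^{1/2}Gf^{1/2}$, where $f^t$ is the flow of the Hamiltonian of \eqref{nf}. The map $G\approx\Id$ is exact symplectic, so it is the implicit midpoint map of a negligible Hamiltonian $W$. Reversibility means that $W$ is $\mc R_0$-even.

We expand $W$ in the monomials $e^{i\langle k,\varphi\rangle}u^j$ and $e^{i\langle k,\varphi\rangle}s^j$, with coefficients depending on $(\xi,us)$. The term with $k=0$ and $j=0$ is added to the Hamiltonian of $f$. Let $\tilde W$ be the sum of the other terms with $|k|\le K$, and solve
\[
Y\circ f^{1/2}-Y\circ f^{-1/2}=\tilde W .
\]
The divisors are $2\sinh\frac12(i\langle k,\alpha\rangle\pm j\Lambda)$. On the whole domain they exceed $c\e$ in absolute value if $j\ne0$, and $\e^{20}/2$ if $j=0$. The function $Y$ is $\mc R_0$-odd, so its time-one map commutes with $\mc R_0$.

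We conjugate by this map and reduce all widths by the fraction $d=\log^{-2}(1/\e)$. Cauchy estimates show that the new perturbation satisfies
\[
\|W_+\|\le\e^{-C}\bigl(\|W\|^2+e^{-cKd}\|W\|\bigr).
\]
After $O(\log(1/\e))$ steps it is less than $\delta_0^2$. The total changes of the chart, of $\alpha$ and of $\Lambda$ are negligible, so the bounds for the divisors remain valid throughout.
\end{proof}

\subsection{Transversal transitions}

Let $\mc N,\mc N'$ be two such charts, possibly equal, whose centres are within $\e^{24}$ of each other. We say that $(\mc N,\xi)$ is \emph{$m$-linked} to $(\mc N',\xi')$ if, for some $n\le C\e^{-1}\log(1/\e)$, the map $\mc G=\mc N'^{-1}\mc F^n\mc N$ sends a real point $(\varphi,\xi,u,0)$ to a point $(\varphi',\xi',0,s')$, where $|u|,|s'|<\varrho/4$ and
\[
|\mc J|\ge m,\qquad\mc J=\det\frac{\partial(\xi',u')}{\partial(\varphi,u)} .
\]
On real balls of radius $\e^{C}$ around these two points, the $C^2$-norms of $\mc G^{\pm1}$ are at most $\e^{-C}$.

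\begin{proposition}\label{Pro:link}
For every real $\xi$ within $\e^{23}$ of the centres there is $\xi'=\xi+O(\e^{30})$ such that $(\mc N,\xi)$ is $e^{-C/\e}$-linked to $(\mc N',\xi')$, with $|u|,|s'|\le\varrho/6$.
\end{proposition}

\begin{proof}
Let $\xi=(E,I_0)$ and let $x_0\in\mc B$ be a point on the orbit of $H$ which connects the periodic orbits of the two charts. Take a real-analytic curve $x(a)$ in the unstable manifold, with $x(0)=x_0$, transversal to the flow. Let $\mathsf u(x,I)$ be the Moser coordinate $u$ of the target orbit, carried back to a neighbourhood of $x_0$ by the flow during a fixed time. By transversality, $\mathsf u(x(a),I_0)$ has a simple zero at $a=0$. Define
\[
\Xi(t,y,a)=(H,I,\mathsf u)\bigl(\mc P_t(x(a),y,I_0)\bigr).
\]
We measure the depth $D$ from $t_*(x_0)$ and write $L=\log(1/\e)$.

\smallskip\emph{The determinant near the singularity.} Let $2\pi D\ge(3+\frac32\delta)L$. By Proposition~\ref{Pro:pass}(a) and Rouch\'e's theorem, the equation $\Xi_3=0$ has a unique solution $a_0(t,y)$ in $|a|\le\e$. It is holomorphic and $O(\e^{1+\delta/2})$, and $|\partial_a\Xi_3|\asymp1$ there. Let $\mc J_0(t,y)$ be the Jacobian of $\Xi$ at $a=a_0$. It is $O(\e^{-C})$, and it equals $\partial_a\Xi_3$ times the Jacobian of
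\[
(t,y)\mapsto(\Xi_1,\Xi_2)\bigl(t,y,a_0(t,y)\bigr).
\]
Since $t_*(x(a_0))-t_*(x_0)=o(\e)$, this map is described by Proposition~\ref{Pro:pass}(c) with $x=x_0$. Cauchy estimates allow us to differentiate those formulae. The first leading term does not depend on $y$, while the second one does. Hence at $2\pi D=(3+2\delta)L$
\[
|\mc J_0|\asymp\e^{-2-2\nu}e^{-(2\pi+\omega)D}\ge\e^3 .
\]

Now put $y=0$. The rectangle $|\Re z|\le L$, $(3+\frac32\delta)L/2\pi\le D\le(C_*+2)L$ has a shape independent of $\e$ and $N$. By the two-constants theorem, its side $D=(C_*+2)L$ contains a point $t_1$ with
\begin{equation}\label{J0}
|\mc J_0(t_1,0)|\ge\e^{C'},
\end{equation}
where $C'$ does not depend on $N$.

\smallskip\emph{The determinant in the charts.} Consider the rectangle
\[
\Pi=\{t:\ |\Re t|\le1/4,\ \Im t\ge0,\ D\ge(C_*+1)L\}.
\]
On $\Pi$ we have $\mc P_t-\Id=O(\e^{30})$, so the change of $\xi$ is much smaller than $\varrho$. Choose $n_\pm=O(L/\e)$ so that, for all $t\in\Pi$, the points $f^{\mp n_\mp}\Phi^t(x_0,0,I_0)$ have respectively $|u|$ and $|s|$ between $c\varrho$ and $\varrho/8$. The point
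\[
\mc N_0^{-1}f^{-n_-}\Phi^t(x(a),y,I_0)
\]
has the form $(\varphi,\xi,u,0)$, and the Jacobian of $(t,y,a)\mapsto(\varphi,u)$ has size $\asymp\varrho$.

We apply $\mc G$ with $n=n_-+n_+$ to this point, for $|a-a_0|\le\e^{50}$. Outside the part described by $\mc P_t$, the trajectory stays near $\bigcup_{|s|\le\sigma}\Phi_h^{is}\mc Q$. There $\mc F\approx f$, and errors grow at most by $\e^{-C}$. So, up to a negligible holomorphic term, the image is
\[
\mc N_0'^{-1}f^{n_+}\Phi^t\mc P_t(x(a),y,I_0).
\]
For this last point, $u'$ is $\Xi_3$ times a factor of size $\asymp1/\varrho$, and $\xi'=(\Xi_1,\Xi_2)$ when $\Xi_3=0$. In particular, the point lies in the domain of the chart.

Consequently the exact equation $u'=0$ has a holomorphic solution $a\approx a_0$, which is real for real $t$ and $y$. At this solution, with $y=0$, the determinant $\mc J$ is a holomorphic function on $\Pi$ bounded by $\e^{-C}$. By \eqref{J0}, $|\mc J(t_1)|\ge\e^{C'}$ if $N$ is large.

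\smallskip\emph{Return to the real domain.} The point $t_1$ is at the distance $\e L$ from the upper side of $\Pi$ and far from the vertical sides. So the harmonic measure of the real side, seen from $t_1$, is at least $c\e L$. Let $m$ be the maximum of $|\mc J|$ on the real side. If $m<1$, the two-constants theorem gives
\[
-C'L\le c\e L\log m+CL .
\]
Hence $m\ge e^{-C''/\e}$.
\end{proof}

\subsection{Construction of a diffusing trajectory}

Links have two further properties. First, they can be reversed, because $\mc R_0\mc G^{-1}\mc R_0=\mc N^{-1}\mc F^n\mc N'$. The determinant $\mc J$ measures the transversality of two three-dimensional planes, and the reversal changes it at most by a factor $\e^{\pm C}$. Second, by the implicit function theorem, an $m$-link with $m=e^{-C/\e}$ persists as an $m/2$-link when either label is changed by at most $m^4$.

Now let $(\mc N,\xi)$ be linked to $(\mc N,\xi')$ by Proposition~\ref{Pro:link}. Then $(\mc N,\xi')$ is linked to $(\mc N,\tilde\xi)$ for \emph{every} $\tilde\xi$ with $|\tilde\xi-\xi|\le e^{-C/\e}$, for a larger $C$. Thus two links move the label by a step of this size in any direction.

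Take $[\omega_-,\omega_+]$ inside the interior of $\mc I$. On the line of Lemma~\ref{Le:line} choose points $\xi_j$ with spacing $\e^{24}$, and at each of them take a chart $\mc N_j$ for a non-resonant family. We move in $\mc N_j$ to the label $\xi_{j+1}$, pass to $\mc N_{j+1}$ by Proposition~\ref{Pro:link}, and repeat. This gives a chain of at most $e^{C/\e}$ links from $\e I<\omega_-$ to $\e I>\omega_+$. All of them are $m$-links with a common $m=e^{-C/\e}$.

We say that a three-dimensional disc is \emph{attached} to $(\mc N,\xi)$ if it is the graph of a map from $(\varphi,u)\in[0,6\pi]^2\times[-\varrho/2,\varrho/2]$ to the remaining coordinates, within $m^{10}$ in $C^1$ of the constant $(\xi,0)$.

\begin{lemma}
Let $(\mc N,\xi)$ be $m$-linked to $(\mc N',\xi')$ in this chain. Every disc attached to $(\mc N,\xi)$ has an iterate, of order at most $2m^{-12}$, which contains a disc attached to $(\mc N',\xi')$.
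\end{lemma}

\begin{proof}
We apply the inverse function theorem on a ball of radius $m^2$ in the disc. It shows that the image under $\mc G$ contains a graph $(\varphi,s)=G_0(\xi,u)$ over the ball of radius $m^4$ around $(\xi',0)$, with $|DG_0|\le m^{-2}$ and $|s|\le\varrho/3$.

Next we make $n=[m^{-12}]$ iterations in the chart $\mc N'$. Following Shilnikov \cite{Shi67}, we prescribe $\varphi_0,\xi_0,s_0$ at the beginning and $u_n$ at the end, with $|s_0|,|u_n|\le\varrho/2$. For the exact map \eqref{nf} this problem has a solution with $|u_0|+|s_n|\le e^{-c\e n}\le\delta_0$. The linearised problem has an inverse of norm at most $n^C$ in the supremum norm. Indeed, we find the variation of $\xi$ by summation. Then we solve for $(u,s)$, where the matrix $\operatorname{diag}(e^\Lambda,e^{-\Lambda})+O(\e\varrho^2)$ is uniformly hyperbolic. Finally we find the variation of $\varphi$ by summation.

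The remainder in Lemma~\ref{Le:nf} is $O(\e^{-C}\delta_0)$ in $C^2$, and $n^C\delta_0\le\delta_0^{1/2}$ for every fixed $C$. So the implicit function theorem gives a true orbit with the same boundary data, and
\[
(\varphi_n,\xi_n,u_0,s_n)=\bigl(\varphi_0+n\alpha(\xi_0,0),\ \xi_0,\ 0,\ 0\bigr)+O(\delta_0^{1/2})\qquad\text{in }C^1 .
\]
We substitute $(\varphi_0,s_0)=G_0(\xi_0,u_0)$ and solve for $u_0$ by contraction. This gives a part of the iterated disc parametrised by $(\xi_0,u_n)$, on which $\partial\varphi_n/\partial\xi_0=n\,\partial_\xi\alpha+O(m^{-2})$. Recall that $(\partial_\xi\alpha)^{-1}=O(1/\e)$. So, as $\xi_0$ runs over the ball of radius $m^{11}$ around $\xi'$, the angle $\varphi_n$ covers a translate of $[0,6\pi]^2$ by a vector of $2\pi\mathbb Z^2$. Moreover $|\partial\xi_0/\partial\varphi_n|\le m^{11}$. This is the required disc.
\end{proof}

Applying the lemma along the chain, we obtain a trajectory of $\mc F$ which follows all the links in at most $e^{C/\e}$ iterates. The changes of variables which relate $\mc F$ to $\widehat T_\e$ alter $\e J_3$ by $O(\e^2)$. Theorem~\ref{Thm6} follows.

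\end{document}
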